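\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lem}[teo]{Lemma}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Qlb}{\overline{\Q}_\ell}

\begin{document}
\title{{\bf On the uniform boundedness of isogenies for modular forms of
weight at least three}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound, independently of the level, the cyclic isogenies of the Galois
representations attached to newforms of weight $k\geq 3$ with coefficient
field of degree at most $d$. If a stable lattice has a stable line modulo
$\lambda^m$, then $m$ is effectively bounded in terms of $k$ and $d$,
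whatever the level and the prime $\lambda$ may be. The residue
characteristic of $\lambda$ is bounded in the same way, provided that it
does not divide the level. Both statements follow from a theorem on
representations of any dimension whose Hodge-Tate weights leave a gap. We
give further consequences for semistable forms, for forms with rational
coefficients and for Hilbert modular forms.
\end{abstract}

\section{Introduction}

This paper is concerned with uniform bounds for the reducibility of
$\lambda$-adic Galois representations modulo powers of $\lambda$. For
newforms of weight at least three and coefficient field of bounded degree we
prove the analogue of Manin's theorem on isogenies of prime power degree,
with an exponent that is effective and does not depend on the prime. We also
prove the analogue of Mazur's isogeny theorem at the primes not dividing the
level.

For elliptic curves over $\Q$, uniform bounds for the $\ell$-primary part go
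back to Manin (cf.\ \cite{Man}). Mazur bounded the prime degrees of isogenies
(cf.\ \cite{Maz}), and Kenku showed that an isogeny class has at most eight
members (cf.\ \cite{Ke}). Cadoret and Tamagawa extended Manin's theorem to
arbitrary families over a curve (cf.\ \cite{CT}). These results rest on the
study of rational points on curves, and newforms of higher weight are not
parametrized by such points. For a given newform, Ribet proved that only
finitely many residual representations are reducible (cf.\ \cite{R1}). This
was made explicit by Billerey and Dieulefait and by Peaucelle (cf.\
\cite{BD}, \cite{Pe}), with bounds that depend on the level. If a fixed small
prime does not divide the level, Deligne's bound at that prime limits the
Eisenstein congruences in terms of the degree of the coefficient field, as in
\cite{DJR} and \cite{BM}. In our main theorem every small prime is allowed to
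divide the level, to any power, and the bound for the exponent allows any
ramification at $\lambda$ as well.

\medskip
\noindent{\bf The Setup: representations with a gap in their Hodge-Tate
weights.}

\medskip
Let $E$ be a number field and $\lambda$ a prime of $E$ above $\ell$. Let
$\OO$ be the ring of integers of $E_\lambda$. We consider a continuous
representation
$$\rho:G_\Q\longrightarrow \GL(V)$$
on an $E_\lambda$-vector space of dimension $n$. We write $\chi$ for the
$\ell$-adic cyclotomic character and give it Hodge-Tate weight $1$. The
Hodge-Tate weights of $\rho$ are those of the underlying
$\Q_\ell$-representation. A {\it Frobenius lift} at $p$ is an element of a
decomposition group at $p$ that induces $x\mapsto x^p$ on the residue field.

We say that $\rho$ is {\it of type $(n,d,w,s)$} if $[E:\Q]\leq d$ and the
following two properties hold.
\begin{itemize}
\item[(H)] The restriction of $\rho$ to $G_{\Q_\ell}$ is Hodge-Tate, with
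weights in $[0,w]$.
\item[(W)] For every prime $p\neq\ell$, ramified or not, the elements of the
Weil group at $p$ have characteristic polynomials with coefficients in $E$.
The eigenvalues of a Frobenius lift at $p$ are algebraic integers, and their
complex absolute values lie between $p^{(w-s)/2}$ and $p^{(w+s)/2}$.
\end{itemize}
Thus $w$ is the weight, and $s$ measures how far the monodromy at a bad prime
can move an eigenvalue away from that weight.

\medskip
\noindent{\bf Condition (G):} {\it Every Hodge-Tate weight $h$ of $\rho$
satisfies $|2h-w|>s$.}

\medskip
\noindent Remark: A newform of weight $k$ gives representations with $n=2$,
$w=k-1$, $s=1$ and Hodge-Tate weights $0$ and $k-1$. They satisfy Condition
(G) exactly when $k\geq 3$.

\medskip
Let $m\geq1$. We say that $\rho$ has a {\it cyclic $\lambda^m$-isogeny} if,
for some stable $\OO$-lattice $T\subset V$, the module $T/\lambda^mT$ has a
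$G_\Q$-stable submodule that is free of rank one over $\OO/\lambda^m$. For
the Tate module of an elliptic curve, this says that some curve in its
isogeny class has a rational cyclic isogeny of degree $\ell^m$. Our main
result is the following:

\begin{teo}\label{main}
There is an effectively computable constant $C=C(n,d,w)$ with the following
property. Let $\rho$ be of type $(n,d,w,s)$ and satisfy Condition (G).
Suppose that $\rho$ has a cyclic $\lambda^m$-isogeny. Then:
\begin{enumerate}
\item[(i)] $m\leq C$.
\item[(ii)] If $\rho$ is crystalline at $\ell$, then $\ell\leq C$.
\end{enumerate}
\end{teo}

The constant does not depend on the ramification set of $\rho$, on the field
$E$ or on $\ell$. Part (ii) is a short variant of the classical method of the
isogeny character (cf.\ \cite{Se}, \cite{Maz}). Part (i) is the main point.
Its proof replaces tame inertia by a quantitative form of Tate's argument
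with normalized traces (cf.\ \cite{Ta}). For modular forms we obtain:

\begin{cor}\label{forms}
Let $k\geq3$ and $d\geq1$. There is an effectively computable constant
$C=C(k,d)$ such that the following holds for every newform $f$ of weight $k$,
of any level $N$ and any nebentypus, whose coefficient field has degree at
most $d$.
\begin{enumerate}
\item[(i)] There is no prime $\lambda$ for which $\rho_{f,\lambda}$ has a
cyclic $\lambda^m$-isogeny with $m>C$.
\item[(ii)] If $\ell>C$ and $\ell\nmid N$, then the residual representation
$\bar\rho_{f,\lambda}$ is absolutely irreducible.
\item[(iii)] If moreover $N$ is square-free and the nebentypus is trivial,
then for these primes the image of $\bar\rho_{f,\lambda}$ contains a
conjugate of $\SL(2,\F_\ell)$.
\end{enumerate}
\end{cor}

When the coefficients are rational we can also say something about the primes
$\ell$ in the level. We call $f$ {\it special} at $p$ if its local component
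at $p$ is a twist of the Steinberg representation. This implies $p\mid N$.
The next corollary, and no other result of this paper, uses the zero-free
half-plane for Dirichlet $L$-functions of the preprint \cite{OAI}.

\begin{cor}\label{rational}
Let $k\geq4$ be even and put $c=1/(25(k-1))$. There is a constant $C=C(k)$
with the following property. Let $f$ be a newform of weight $k$ and level $N$
with rational coefficients and trivial nebentypus. If $\ell>C$ and
$\bar\rho_{f,\ell}$ is reducible, then $\ell\mid N$ and $f$ is special at
every prime $p\leq\ell^{c}$.

In particular, if $f$ is not special at a given prime $q$, then the product
over all $\ell$ of the numbers of homothety classes of stable lattices in
$\rho_{f,\ell}$ is bounded in terms of $k$ and $q$.
\end{cor}

So the full analogue of the theorem of Mazur and Kenku holds, for example,
for these forms when the level is odd. By modularity (cf.\ \cite{GY}) it also
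holds for the middle cohomology of the rigid Calabi-Yau threefolds over $\Q$
with good reduction at a given prime.

Since Theorem \ref{main} is valid in every dimension, it can be applied to
tensor inductions. In this way we get bounds that depend on the base field
only through its degree:

\begin{cor}\label{hilbert}
Let $k_1,\dots,k_g\geq2$ be integers of the same parity such that
$$|\pm(k_1-1)\pm\cdots\pm(k_g-1)|>g$$
for every choice of signs, and let $d\geq1$. There is an effectively
computable constant $C=C(k_1,\dots,k_g,d)$ with the following property. Let
$F$ be a totally real field of degree $g$, and $f$ a Hilbert newform over $F$
of weight $(k_1,\dots,k_g)$ whose coefficient field has degree at most $d$.
If the representation $\rho_{f,\lambda}$ of $G_F$ has a cyclic
$\lambda^m$-isogeny, then $m\leq C$. If in addition $\ell$ is prime to the
level of $f$ and to the discriminant of $F$, then $\ell\leq C$.
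\end{cor}

The hypothesis holds, for instance, for odd $g$ and parallel weight
$k\geq g+2$.

\medskip
\noindent Remarks:

\noindent 1- We do not obtain Mazur's theorem in higher weight without
restriction: in general we do not bound the primes $\ell$ that divide the
level. For rational coefficients and even weight, what is left is the case
described in Corollary \ref{rational}. In weight two this is the case that
Mazur excludes by means of the Eisenstein quotient of $J_0(\ell)$.

\noindent 2- The bound on the degree of the coefficient field cannot be
dropped from Corollary \ref{forms} (ii). In a fixed even weight $k\geq4$, the
representation $1\oplus\bar\chi^{k-1}$ comes from a newform of level prime to
$\ell$ for every large $\ell$ (cf.\ \cite{BM}).

\section{Previous results and tools}

We begin with the local properties of modular Galois representations. They
are due to Deligne, Carayol, Scholl and Saito (cf.\ \cite{De}, \cite{Ca},
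\cite{Sc}, \cite{Sa}).

\begin{teo}\label{local}
Let $f$ be a newform of weight $k\geq2$, level $N$ and coefficient field $E$.
Then $\rho_{f,\lambda}$ is potentially semistable at $\ell$ with Hodge-Tate
weights $0$ and $k-1$, and it is crystalline if $\ell\nmid N$. At every prime
$p$, including $p=\ell$, its Weil-Deligne representation corresponds to the
local component of $f$, and has traces in $E$. For $p\neq\ell$, the
eigenvalues of a Frobenius lift at $p$ are algebraic integers. Their complex
absolute values are $p^{k/2}$ and $p^{k/2-1}$ if $f$ is special at $p$, and
they are equal to $p^{(k-1)/2}$ otherwise.
\end{teo}

The same statements hold for a Hilbert newform of weight $(k_1,\dots,k_g)$,
at each prime of the base field (cf.\ \cite{Ca}, \cite{Tay}, \cite{Bl},
\cite{Sk}). One replaces $p$ by the norm of the prime and $k$ by
$k_0=\max k_i$. The Hodge-Tate weights attached to the $i$-th embedding are
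$\frac12\big((k_0-1)\pm(k_i-1)\big)$.

Next we need the action of inertia at $\ell$ on a residual representation.
Recall that the {\it tame inertia weights} are the exponents of the
fundamental characters in its semi-simplification. Part (a) below is due to
Fontaine and Laffaille (cf.\ \cite{FL}). For part (b), which is used only in
Corollary \ref{rational}, see \cite{Cs} and \cite{CS}.

\begin{teo}\label{tame}
Let $K/\Q_\ell$ be a finite extension with ramification index $e_K$. Let $T$
be a stable lattice in a semistable $\Q_\ell$-representation of $G_K$ with
Hodge-Tate weights in $[0,w]$, and assume that $e_Kw<\ell-1$.
\begin{enumerate}
\item[(a)] If $K=\Q_\ell$ and the representation is crystalline, the tame
inertia weights of $T/\ell T$ are its Hodge-Tate weights.
\item[(b)] In general, the tame inertia weights of $T/\ell T$ lie in
$[0,e_Kw]$.
\end{enumerate}
\end{teo}

We write $v$ for the valuation of $\C_\ell$ with $v(\ell)=1$, and $\log$ for
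the $\ell$-adic logarithm with $\log\ell=0$. It commutes with the Galois
action, and $v(\log x)=v(x-1)$ whenever $v(x-1)>1/(\ell-1)$. The symbol
$\log_2$ always denotes the real logarithm to base $2$. The following is the
theorem of Ax (cf.\ \cite{Ax}), in which we have replaced the constant
$\ell/(\ell-1)^2$ by its maximum.

\begin{teo}\label{ax}
Let $M\subset\Qlb$ be an algebraic extension of $\Q_\ell$, and let
$z\in\Qlb$ satisfy $v(\sigma z-z)\geq r$ for all $\sigma\in G_M$. Then there
is $z'\in M$ with $v(z-z')\geq r-2$.
\end{teo}

Finally, we use two results on primes. The first is Linnik's theorem (cf.\
\cite{IK}, Chapter 18): there is an effective absolute constant $c_0$ such
that, for every prime $\ell$, some prime $p\leq\ell^{c_0}$ is congruent to
$1$ modulo $\ell$. The second is the theorem of \cite{OAI} that no Dirichlet
$L$-function vanishes in the half-plane ${\rm Re}(s)>7/8$. By the explicit
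formula (cf.\ \cite{Da}, Chapters 19 and 20) it gives, for every odd prime
$\ell$ and every $x\geq2$,
\begin{equation}\label{charsum}
\sum_{p\leq x}\Big(\frac{p}{\ell}\Big)\ln p\ \ll\ x^{7/8}\ln^2(\ell x),
\end{equation}
with an absolute implied constant.

\section{Proof of the Main Theorem}

Let $\rho$ be as in Theorem \ref{main}. Fix an embedding of $E_\lambda$ in
$\Qlb$ and a decomposition group $G_{\Q_\ell}\subset G_\Q$. By assumption
there are a stable lattice $T$, a vector $t\in T\setminus\lambda T$ and a
character $\psi:G_\Q\to(\OO/\lambda^m)^\times$ such that
$$\rho(\sigma)t\equiv\psi(\sigma)t\pmod{\lambda^mT}\qquad(\sigma\in G_\Q).$$
We also write $\psi(\sigma)$ for any lift of this value to $\OO$. Put
$$a=v(\lambda^m)\geq m/d,\qquad b=a/n,$$
and write $x\equiv_b y$ when $v(x-y)\geq b$. Three observations are common to
both parts of the theorem.

First, let $P$ be the characteristic polynomial of $\rho(\sigma)$. Applying
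$P(\rho(\sigma))=0$ to $t$, we find that $v(P(\psi(\sigma)))\geq a$. Hence
\begin{equation}\label{eigen}
\psi(\sigma)\equiv_b\alpha\quad\hbox{for some eigenvalue $\alpha$ of
$\rho(\sigma)$.}
\end{equation}

Second, let $e$ be the least common multiple of the integers $r$ with
$\varphi(r)\leq nd$. If $\sigma$ lies in an inertia group at $p\neq\ell$, the
eigenvalues of $\rho(\sigma)$ are roots of unity by Grothendieck's monodromy
theorem. By (W) they have degree at most $nd$ over $\Q$, so (\ref{eigen})
gives $\psi(\sigma)^e\equiv_b1$. Thus $\psi^e$, taken modulo the elements of
valuation at least $b$, is a character with finite image that is unramified
at every prime other than $\ell$. By the Kronecker-Weber theorem it factors
through $\chi$, that is,
\begin{equation}\label{kw}
\chi(\sigma)=\chi(\sigma')\quad\Longrightarrow\quad
\psi(\sigma)^e\equiv_b\psi(\sigma')^e .
\end{equation}

Third, let $\alpha$ be an eigenvalue of a Frobenius lift at $p\neq\ell$, let
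$h$ be a Hodge-Tate weight of $\rho$, and let $r\geq1$. By (W) and (G), the
algebraic integer $\alpha^r-p^{hr}$ is not zero. Its degree is at most $nd$.
Condition (G) implies $s<w$, so its conjugates have absolute value at most
$2p^{wr}$. Taking the norm to $\Q$ we get
\begin{equation}\label{liouville}
\ell^{\,v(\alpha^r-p^{hr})}\leq(2p^{wr})^{nd}.
\end{equation}

\subsection{Part (i)}

Put $L=E_\lambda$ and $D=[L:\Q_\ell]\leq d$. The first lemma says that, up to
the precision $b$, the character $\psi$ has one of the Hodge-Tate weights of
$\rho$.

\begin{lem}\label{period}
There are a Hodge-Tate weight $h$ of $\rho$ and an element
$z\in\Qlb^\times$ such that
$$\psi(\sigma)\equiv_b\chi(\sigma)^h\,\frac{\sigma z}{z}\qquad
\hbox{for all }\sigma\in G_L .$$
\end{lem}

\noindent{\it Proof.} The group $G_L$ acts semilinearly on
$W=V\otimes_L\C_\ell$, which is a direct summand of
$V\otimes_{\Q_\ell}\C_\ell$. So $W$ has a basis $x_1,\dots,x_n$ with
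$\sigma x_i=\chi(\sigma)^{h_i}x_i$, where each $h_i$ is a Hodge-Tate weight
of $\rho$. Let $W_i$ be the span of $x_1,\dots,x_i$, and put
$$\Lambda=T\otimes_\OO\OO_{\C_\ell},\qquad \Lambda_i=\Lambda\cap W_i.$$
A finitely generated torsion-free module over a valuation ring is free. By
descending induction on $i$, each $\Lambda_{i-1}$ is therefore a free direct
summand of $\Lambda_i$. Choose a basis $f_1,\dots,f_n$ of $\Lambda$ such that
$f_1,\dots,f_i$ is a basis of $\Lambda_i$ for every $i$. We have
$f_i\in y_ix_i+W_{i-1}$ for some $y_i\in\C_\ell^\times$, and hence
$$\sigma f_i\in\chi(\sigma)^{h_i}\frac{\sigma y_i}{y_i}\,f_i+\Lambda_{i-1}.$$

Write $t=\sum t_if_i$, and for $0\leq i\leq n$ put
$$\mu_i=\min\{a,\,v(t_{i+1}),\dots,v(t_n)\}.$$
Then $\mu_n=a$, and $\mu_0=0$ because $t\notin\lambda T$. So there is an
index $i$ with $\mu_i-\mu_{i-1}\geq a/n=b$, and for this index
$v(t_i)=\mu_{i-1}$. Now take the $i$-th coordinate of
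$\sigma t-\psi(\sigma)t\in\lambda^m\Lambda$. The terms $\sigma(t_jf_j)$ with
$j<i$ do not contribute to it, and those with $j>i$ contribute elements of
valuation at least $\mu_i$. Hence
$$v\Big(\sigma(t_i)\,\chi(\sigma)^{h_i}\frac{\sigma y_i}{y_i}
-\psi(\sigma)t_i\Big)\geq\mu_i .$$
Dividing by $t_i$, we obtain the required congruence with $h=h_i$ and
$z=t_iy_i\in\C_\ell^\times$. It remains true if we replace $z$ by any $z'$
with $z'/z\equiv_b1$, so we may take $z$ algebraic. \hfill$\Box$

\medskip
The second lemma is a quantitative form of Tate's theorem that a character of
infinite order of the cyclotomic tower has no period in $\C_\ell$. It is
important for us that the loss of precision does not depend on $\ell$.

\begin{lem}\label{tate}
Assume that $b>3$. Let $Z\in\Qlb^\times$ satisfy $\sigma Z/Z\equiv_b1$ for
all $\sigma\in G_L$ with $\chi(\sigma)=1$. If $\gamma\in G_L$ and
$u\in\OO^\times$ satisfy $\gamma Z/Z\equiv_bu$, then
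$$v(\log u)>b-3-\log_2D .$$
\end{lem}

\noindent{\it Proof.} Let $M=L(\mu_{\ell^\infty})$. Define
$R:\Qlb\to\Q_\ell$ by
$$R(x)=\Tr_{K/\Q_\ell}(x)/[K:\Q_\ell],$$
where $K$ is any finite extension containing $x$. This map is
$\Q_\ell$-linear and Galois invariant. We claim that
\begin{equation}\label{trace}
v(R(x))>v(x)-1-\log_2D\qquad(x\in M^\times).
\end{equation}
On roots of unity of $\ell$-power order, $R$ takes only the values $1$,
$-1/(\ell-1)$ and $0$. So it maps the ring of integers
$\Z_\ell[\mu_{\ell^j}]$ of $\Q_\ell(\mu_{\ell^j})$ into $\Z_\ell$, and
therefore it lowers valuations on this field by less than $1$. For
$x\in L(\mu_{\ell^j})$ we have $R(x)=R(x')/D'$, where $x'$ is the trace of
$x$ to $\Q_\ell(\mu_{\ell^j})$ and $D'\leq D$ is the degree of
$L(\mu_{\ell^j})$ over that field. Since $v(x')\geq v(x)$ and
$v(D')\leq\log_2D$, the claim follows.

By Theorem \ref{ax} there is $Z'\in M$ with $v(Z'/Z-1)\geq b-2$. Then
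$$v\Big(\frac{\gamma Z'}{uZ'}-1\Big)\geq b-2>1\geq\frac1{\ell-1}.$$
Taking logarithms and putting $Y=\log Z'\in M$, we get
$$\gamma Y-Y=\log u+\varepsilon,\qquad \varepsilon\in M,\quad
v(\varepsilon)\geq b-2 .$$
There is nothing to prove if $\log u=0$. Otherwise we divide by $\log u$,
which lies in $L$ and so is fixed by $\gamma$, and we apply $R$. The left
side vanishes, so $R(\varepsilon/\log u)=-1$. Now (\ref{trace}) gives
$0>b-2-v(\log u)-1-\log_2D$. \hfill$\Box$

\medskip
We can now bound $m$. Since $m\leq dnb$, it is enough to bound $b$, and we
may assume that $b>3$. Take $h$ and $z$ as in Lemma \ref{period}, and put
$\theta=\psi^e\chi^{-he}$ and $Z=z^e$. Then
$\theta(\sigma)\equiv_b\sigma Z/Z$ for $\sigma\in G_L$. By (\ref{kw}), the
value of $\theta$ at any $\sigma\in G_\Q$ depends, up to $\equiv_b$, only on
$\chi(\sigma)$. In particular $Z$ satisfies the hypothesis of Lemma
\ref{tate}.

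By Linnik's theorem there is a prime $p\equiv1\pmod\ell$ with
$p\leq\ell^{c_0}$. It does not matter whether $\rho$ ramifies at $p$. Let
$\Phi$ be a Frobenius lift at $p$, so that $\chi(\Phi)=p$. The index of
$\chi(G_L)$ in $\Z_\ell^\times$ divides $D$, so there is $\gamma\in G_L$ with
$\chi(\gamma)=p^D$. Therefore
$$\frac{\gamma Z}{Z}\equiv_b\theta(\gamma)\equiv_b\theta(\Phi)^D\equiv_b u,
\qquad\hbox{where }u=\big(\psi(\Phi)/p^h\big)^{eD}\in\OO^\times .$$
Lemma \ref{tate} shows that $v(\log u)>b-3-\log_2d$.

The reduction of $\theta$ modulo $\lambda$ is a character of $\Z_\ell^\times$
of order prime to $\ell$, so it is trivial on $p\in1+\ell\Z_\ell$. Hence
$u\equiv1\pmod\lambda$, which gives $v(u-1)\geq1/d$. If $\ell>d+1$, put
$Q=1$. If $\ell\leq d+1$, let $Q$ be the least power of $\ell$ greater than
$d$. In both cases
$$Q\leq d(d+1),\qquad v(u^Q-1)>\frac1{\ell-1};$$
in the second case this follows from the inequality
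$v(x^\ell-1)\geq\min\{\ell\,v(x-1),\,v(x-1)+1\}$. We conclude that
$$v(u^Q-1)=v(Q\log u)>b-3-\log_2d .$$

Put $r=eDQ\leq ed^2(d+1)$. By (\ref{eigen}) there is an eigenvalue $\alpha$
of $\rho(\Phi)$ with $u^Q\equiv_b(\alpha/p^h)^r$. Thus
$v(\alpha^r-p^{hr})>b-3-\log_2d$. On the other hand, (\ref{liouville}) and
$p\leq\ell^{c_0}$ give $v(\alpha^r-p^{hr})\leq nd(1+c_0wr)$. Altogether,
$$m\leq dn\Big(3+\log_2d+nd\big(1+c_0\,w\,e\,d^2(d+1)\big)\Big),$$
and part (i) is proved.

\subsection{Part (ii)}

Suppose that $\rho$ is crystalline at $\ell$. We may assume that $\ell>w+2$.
Let $\bar\psi$ be the reduction of $\psi$ modulo $\lambda$. It is a character
of $G_\Q$ of order prime to $\ell$, so its restriction to the inertia group
at $\ell$ is $\bar\chi^h$ for some $0\leq h\leq\ell-2$. This character of
inertia occurs in $T/\ell T$. By Theorem \ref{tame} (a), $h$ is a Hodge-Tate
weight of $\rho$.

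The character $\bar\psi^e\bar\chi^{-he}$ is unramified at every prime, so it
is trivial. We evaluate it on a Frobenius lift at $2$. By (\ref{eigen}), some
eigenvalue $\alpha$ of this lift satisfies $v(\alpha^e-2^{he})>0$. Then
$\ell$ divides the norm of the non-zero algebraic integer $\alpha^e-2^{he}$,
and as in (\ref{liouville}) we obtain
$$\ell\leq2^{(we+1)nd}.$$
This completes the proof of Theorem \ref{main}.

\section{Proof of the Corollaries}

\subsection{Proof of \ref{forms}}

By Theorem \ref{local}, the representation $\rho_{f,\lambda}$ is of type
$(2,d,k-1,1)$. Its Hodge-Tate weights satisfy $|2h-w|=k-1>1$, so Theorem
\ref{main} applies. This gives (i), and also the irreducibility of
$\bar\rho_{f,\lambda}$ over the residue field when $\ell>C$ and
$\ell\nmid N$. As $\bar\rho_{f,\lambda}$ is odd and $\ell>2$, it is then
absolutely irreducible.

To deduce (iii) we follow the argument of Serre and Ribet for semistable
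representations (cf.\ \cite{Se}, \cite{R2}). Enlarge $C$ so that $C>5k$. If
$\ell$ divides the order of the image, then the image contains a conjugate of
$\SL(2,\F_\ell)$ by Dickson's classification. Suppose that it does not. The
inertia groups at the primes dividing $N$ act unipotently, hence trivially.
The inertia group at $\ell$ acts through $1\oplus\bar\chi^{k-1}$, or through
the $(k-1)$-th powers of the two fundamental characters of level two (cf.\
\cite{Ed}, Theorems 2.5 and 2.6). Its projective image is therefore cyclic of
order at least $(\ell-1)/(k-1)>5$. This excludes $A_4$, $S_4$ and $A_5$, so
the projective image of $G_\Q$ is dihedral. A cyclic subgroup of order
greater than two in a dihedral group consists of rotations. The quadratic
field cut out by the subgroup of rotations is thus unramified at every prime,
which is impossible.

\subsection{Proof of \ref{rational}}

Let $\ell$ be large in terms of $k$, and let
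$\bar\psi:G_\Q\to\F_\ell^\times$ be the character on a stable line modulo
$\ell$. Corollary \ref{forms} (ii) shows that $\ell\mid N$. For the remaining
assertion we adapt Mazur's analysis of the isogeny character (cf.\
\cite{Maz}, and also \cite{LV}, where the last step is carried out under the
generalized Riemann hypothesis).

Here $n=2$ and $d=1$, so $e=12$, and $\bar\psi^{12}$ is unramified outside
$\ell$. The Weil-Deligne representation at $\ell$ also has rational traces.
Hence inertia acts on it through a finite group of exponent dividing $12$,
which is tame and therefore cyclic. It follows that $\rho_{f,\ell}$ becomes
semistable over $K=\Q_\ell(\ell^{1/12})$. Let $\omega$ be the fundamental
character of level one of $K$. It maps the inertia group of $K$ onto
$\F_\ell^\times$, and on this group $\omega^{12}=\bar\chi$. If
$\bar\psi=\bar\chi^i$ on the inertia group of $\Q_\ell$, then Theorem
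\ref{tame} (b) shows that $12i\equiv j\pmod{\ell-1}$ for some
$0\leq j\leq12(k-1)$. Therefore
$$\bar\psi^{12}=\bar\chi^{\,j}\quad\hbox{on }G_\Q .$$

Let $p\leq\ell^c$ be a prime, $\Phi$ a Frobenius lift at $p$, and $\alpha$ an
eigenvalue of $\rho_{f,\ell}(\Phi)$ that reduces to $\bar\psi(\Phi)$. The
norm of $\alpha^{12}-p^j$ is divisible by $\ell$, and its absolute value is
at most $4p^{24(k-1)}<\ell$. So $\alpha^{12}=p^j$. If $j\neq6(k-1)$, then
$|\alpha|\neq p^{(k-1)/2}$, and $f$ is special at $p$ by Theorem \ref{local}.
As $j$ does not depend on $p$, this is the desired conclusion.

It remains to exclude $j=6(k-1)$. In that case $\alpha^2=\zeta p^{k-1}$ for a
root of unity $\zeta$. The other eigenvalue is $p^{k-1}/\alpha$, so the trace
$\tau\in\Q$ of $\rho_{f,\ell}(\Phi)$ satisfies
$$\tau^2=(2+\zeta+\zeta^{-1})\,p^{k-1}.$$
The factor in parentheses is then an integer between $0$ and $4$. Since $k-1$
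is odd, it must be $0$ when $p>3$. Thus $\bar\psi(\Phi)^2=-p^{k-1}$ in
$\F_\ell$, and $-p$ is a square modulo $\ell$. The Legendre symbol modulo
$\ell$ is therefore constant on the primes $3<p\leq\ell^c$. For large $\ell$
this contradicts (\ref{charsum}) with $x=\ell^c$.

Suppose finally that $f$ is not special at $q$. Then $\bar\rho_{f,\ell}$ is
irreducible for all $\ell>\max\{C,q^{1/c}\}$, and for these primes there is a
single homothety class of stable lattices. For each of the other primes, the
classes of stable lattices form a subtree of the Bruhat-Tits tree, whose
vertices have $\ell+1$ neighbours. Two stable lattices at distance $m$ give a
cyclic $\ell^m$-isogeny, so the diameter of this subtree is bounded by
Corollary \ref{forms} (i). This proves the last assertion.

\subsection{Proof of \ref{hilbert}}

Let $\rho$ be the tensor induction of $\rho_{f,\lambda}$ from $G_F$ to
$G_\Q$. It has dimension $2^g$. If $t\in T$ spans a $G_F$-stable line modulo
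$\lambda^m$, then $t\otimes\cdots\otimes t$ spans a $G_\Q$-stable line modulo
$\lambda^m$ in the tensor induction of $T$. So $\rho$ has a cyclic
$\lambda^m$-isogeny. We check that it is of type $(2^g,d,w,g)$ with
$w=g(k_0-1)$.

Let $F'$ be the Galois closure of $F$, and let $\tau_1,\dots,\tau_g$
represent the cosets in $G_\Q/G_F$. On $G_{F'}$, the representation $\rho$ is
the tensor product of the representations
$\sigma\mapsto\rho_{f,\lambda}(\tau_i^{-1}\sigma\tau_i)$. Hence $\rho$ is
Hodge-Tate, and its weights $h$ lie in $[0,w]$ and satisfy
$$2h-w=\pm(k_1-1)\pm\cdots\pm(k_g-1).$$
This gives (H), and the hypothesis on the weight is Condition (G) with $s=g$.

Now let $\sigma$ lie in the Weil group at $p\neq\ell$. The trace of
$\rho(\sigma)$ is a product of traces of $\rho_{f,\lambda}$ on elements of
Weil groups of $F$ above $p$, one for each cycle of $\sigma$ on $G_\Q/G_F$.
So it lies in $E$. The same is true for the powers of $\sigma$, and hence the
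characteristic polynomial of $\rho(\sigma)$ has coefficients in $E$. If
$\sigma$ is a Frobenius lift, then $\sigma^{g!}\in G_{F'}$. Each eigenvalue
of $\rho(\sigma^{g!})$ is a product of $g$ algebraic integers whose complex
absolute values lie between $p^{g!(k_0-2)/2}$ and $p^{g!k_0/2}$. This gives
(W) with $s=g$, and Theorem \ref{main} (i) bounds $m$.

If $\ell$ is prime to the level and to the discriminant of $F$, then $F'$ is
unramified at $\ell$ and $\rho$ is crystalline over its completions above
$\ell$. So $\rho$ is crystalline at $\ell$, and Theorem \ref{main} (ii)
bounds $\ell$.

\end{document}
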